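\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
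\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On complements of K-semistable Fano cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F.~Ambro proved the toric case of Shokurov's conjecture that an $\epsilon$-lc germ has an $\epsilon$-lc complement of bounded index, and asked whether the underlying reduction to finitely many series has a non-toric counterpart. We construct such a reduction for all K-semistable log Fano cone singularities, in every dimension and with no lower bound on the volume, and prove the conjecture for them when $\epsilon\le 1$. Shokurov's index conjecture follows in the same range. The main tool is a flatness theorem for Calabi--Yau pairs of Fano type, in which prime divisors take the place of lattice points.
\end{abstract}

\maketitle

\section{Introduction}

In high dimension, singularities with minimal log discrepancy at least $\epsilon$ cannot be listed, and they do not form a bounded family. Borisov~\cite{Bor99} found that the $\Q$-factorial toric ones still come in finitely many series. Ambro~\cite{Amb22} interpreted a series as a projection of a lattice-free polytope onto a bounded lattice-free polytope, and raised the question of extending this picture beyond toric varieties. From it he deduced the toric case of a conjecture of Shokurov (see~\cite{Sho20}). For germs, the conjecture says that if $\mld_P(X,B)\ge\epsilon$, then there is $B^+\ge B$ with $n(K+B^+)\sim0$ and $\mld_P(X,B^+)\ge\epsilon$, where $n$ is bounded.

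The difficulty lies in keeping the \emph{same} $\epsilon$. Bounded lc complements exist by Birkar~\cite{Bir19}. Bounded klt complements were constructed over curves by Birkar~\cite{Bir23b}, over surfaces by B.~Chen~\cite{Che24}, and in general in the preprints~\cite{OAI1,OAI2}. These results do not preserve $\epsilon$. The sharp form implies Shokurov's index conjecture, and outside the toric case it is known for surfaces~\cite{CH21}.

We treat K-semistable log Fano cones. This class contains all klt toric pairs, all quotient singularities and the cones over all K-semistable Fano varieties. Every klt singularity degenerates to one of its members~\cite{XZ25}. The members with volume bounded from below form a bounded family~\cite{XZ24}, so the problem concerns volumes tending to zero. As in~\cite{Amb22}, a coefficient is \emph{$r$-hyperstandard} if it equals $1-\frac xq$ with $x\in\frac1r\Z\cap[0,1]$ and $q\in\Z_{\ge1}$. We work over $\C$. Our main result is

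\begin{thm}\label{main}
Fix $d,r\ge1$ and $\epsilon\in(0,1]$. There exist a positive integer $n$ and $\eta>0$ with the following property. Let $P\in(X,B)$ be a K-semistable log Fano cone singularity of dimension $d$, with $r$-hyperstandard coefficients. If $\mld_P(X,B)>\epsilon-\eta$, then there exists $B^+\ge B$ such that
$$
n(K_X+B^+)\sim0\quad\text{and}\quad\mld_P(X,B^+)\ge\epsilon .
$$
\end{thm}

K-semistability enters only through a lower bound on an $\alpha$-invariant (Theorem~\ref{balanced}). The torus may have rank one, and the singularity need not be isolated. The theorem has the following application.

\begin{thm}\label{app}
Fix $d,r\ge 1$, and let $P\in(X,B)$ range over the singularities of Theorem~\ref{main}.
\begin{itemize}
\item[a)] If $\mld_P(X,B)=a\le1$, then the Cartier index of $K_X+B$ at $P$ is bounded in terms of $d,r,a$.
\item[b)] The values of $\mld_P(X,B)$ in $[0,1]$ satisfy the ascending chain condition. In particular they miss some interval $(1-\eta,1)$.
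\end{itemize}
\end{thm}

For comparison, the index conjecture is known for quotient singularities~\cite{NS25}, and it fails without the klt hypothesis~\cite{NS26}. The gap below $1$ is known for threefolds~\cite{Jia21}. Moraga~\cite{Mor21} proved the ascending chain condition near zero in regularity one. We do not prove the conjectures for arbitrary klt germs, nor for $\epsilon>1$. What we obtain for an arbitrary germ is Corollary~\ref{allklt}.

The toric proof divides out the short lattice vectors and then finds lattice points in the large fibres of the projection. In our setting the short vectors are certain prime divisors over a compactification of $X$. They are horizontal for a Fano type fibration, whose base plays the role of the series. The essential step is to find \emph{integral} valuations near a prescribed position in a fibre, with no loss in log discrepancy. A valuation with bounded denominator would only give a klt complement. We get exact control from the observation that minimal log discrepancies below $1$ do not change upon restriction to a horizontal lc place (Lemma~\ref{source}). This is the only reason for the restriction $\epsilon\le1$.

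Section 2 contains the flatness theorem (Theorem~\ref{flat}). It uses towers of Mori fibre spaces in the manner of~\cite{Bir23b,OAI2}, and Koll\'ar's sources of lc centres~\cite[\S4.5]{Kol13}. In Section 3 we construct the reduction of a sequence of cones and bound its local geometry. In Section 4 we construct the complements.

\section{Geometry of numbers on Calabi--Yau pairs}

\subsection{Preliminary}

Fields are finitely generated over $\C$, of bounded transcendence degree. A \emph{prime divisor} of a field is a divisorial valuation with value group $\Z$. A \emph{valuation} is a non-negative rational multiple of a prime divisor, and functions of prime divisors are extended by homogeneity. The restriction of a valuation to a subfield is again a valuation. We use freely the MMP on varieties of Fano type~\cite{BCHM}.

A \emph{form} of degree $n$ on a field $L$ is a non-zero rational $n$-canonical form $\omega$. We take $n$ even, so that residues carry no sign. On each normal model, $\Delta=-\frac1n\Div\omega$ satisfies $n(K+\Delta)\sim0$. We write $A_\omega$ for the log discrepancy of these sub-pairs.

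Let $K\subset L$ be a subfield. A valuation of $L$ is \emph{horizontal} if it is trivial on $K$. We call $(L,\omega)$ \emph{Calabi--Yau over $K$} if $A_\omega\ge0$ on horizontal valuations and $\Delta\ge0$ on some normal projective model $V$ of $L$ over $K$. We do not require $V$ to be geometrically connected.

On a log smooth model, every prime divisor centred in the negative part $\Delta^-$ has $A_\omega>1$, so it is exceptional over $V$. Hence $\Delta^-$ has numerical dimension zero. Conversely, this condition and $A_\omega\ge 0$ imply the Calabi--Yau property, by the next lemma.

\begin{lem}\label{contract}
Let $W\to Z$ be a projective contraction and $(W,\Gamma)$ a log smooth pair with rational boundary, such that $K_W+\Gamma\sim_{\Q,Z}E\ge0$. Suppose that $E$ has numerical dimension zero on the generic fibre, and that every prime divisor on $Z$ is dominated by a prime divisor on $W$ outside $\Supp E$. Then some MMP over $Z$ contracts exactly the components of $E$.
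\end{lem}

\begin{proof}
An MMP with scaling contracts only components of $E$. By~\cite[Theorem 1.1]{Gon11} it terminates on the generic fibre. After that $E$ is very exceptional over $Z$, and~\cite[Theorem 1.8]{Bir12} applies.
\end{proof}

By spreading out, the lemma also applies over a field or over the local ring of a prime divisor.

Fix a prime divisor $\nu$ of $K$ with uniformizer $t$. A valuation $u$ of $L$ is \emph{over $\nu$} if $u|_K$ is a positive multiple of $\nu$, and then $u(t)$ is its \emph{multiplicity}. A \emph{place} is a prime divisor over $\nu$ of the algebraic closure of $K$ in $L$. Over each place, $A_\omega(u)/u(t)$ attains a minimum, and the valuations attaining it are called \emph{minimizers}. If $K$ is algebraically closed in $L$, this minimum is the \emph{discriminant} $A_K(\nu)$.

A \emph{weight} is a function $a(u)=A_\omega(u)+\gamma u(t)$ on valuations over $\nu$, with $\gamma\in\Q$. If $a\ge0$ over a place $\nu'$, we put
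$$
\fm(L,\nu')=\min\big(\{1\}\cup\{a(u);\ u\text{ a prime divisor over }\nu'\}\big).
$$

We also need generalized pairs, which we encode by their log discrepancies. For a function $A$ on the prime divisors of $L$, put $\bB=\sum_D(1-A(D))D$ and $\bM=-\bK-\bB$, where $\bK$ is a canonical b-divisor. We say that $A$ is \emph{of Calabi--Yau type} if $\bM$ is a nef $\Q$-Cartier b-divisor. It has \emph{index} $n$ if its values lie in $\frac1n\Z$, and then $n\bM$ is b-Cartier. It is \emph{effective} on a model $V$ if $A\le1$ on the prime divisors on $V$. If moreover $V$ is $\Q$-factorial, then $A\le A_V$, where $A_V$ is the log discrepancy of $V$ itself.

The functions of Calabi--Yau type include every $A_\omega$. They are stable under rational convex combinations and under adding a \emph{support function} $u\mapsto\max_ju(f_j)$, with finitely many $f_j\in L^*\otimes\Q$. Suppose that $K$ is algebraically closed in $L$, and that $A$ is of Calabi--Yau type, effective on a projective model over $K$ and non-negative on horizontal valuations. Then the discriminant $A_K$ is of Calabi--Yau type. This is the canonical bundle formula of~\cite[Theorem 1.4]{Fil20}.

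\subsection{Restriction to lc places}

\begin{lem}\label{source}
Let $(L,\omega)$ be Calabi--Yau over $K$, and let $E$ be a horizontal prime divisor with $A_\omega(E)=0$. Then its residue field $L_E$, with the residue of $\omega$, is Calabi--Yau over $K$. Let $\nu''$ be any place for $L_E$, and let $\nu'$ be the place for $L$ below it.
\begin{itemize}
\item[1)] Every prime divisor of $L_E$ over $\nu''$ lifts to a prime divisor of $L$ over $\nu'$ with the same multiplicity and the same weight.
\item[2)] If $a\ge0$ over $\nu'$, then $\fm(L_E,\nu'')=\fm(L,\nu')$.
\end{itemize}
In particular, the minimum of $A_\omega(u)/u(t)$ is the same over $\nu''$ as over $\nu'$.
\end{lem}

\begin{proof}
By Lemma~\ref{contract} there is a model containing $E$ on which $\Delta\ge0$. The first claim then follows from adjunction. Replacing $K$ by its algebraic closure in $L$, we may suppose $\nu'=\nu$.

1) Realize the given prime divisor as a divisor on $E$, on a smooth model on which $E$ is smooth. Take the monomial valuation with value $k$ on $E$ and value $1$ on a transverse equation of that divisor. For $k\gg0$ it has the required properties.

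2) By 1), only the inequality $\le$ remains. Let $u$ be a prime divisor over $\nu$ with $a(u)=1-b<1$. Take a log smooth projective model over $\cO_\nu$ containing $u$ and $E$, and let $\Theta$ be the sub-boundary on it defined by $a$. Subtract from $\Theta$ a small multiple of $\Div t$, keeping the coefficient of $u$ positive. Then raise the negative horizontal coefficients to $0$, and raise the coefficients of all vertical components other than $u$ to $1$.

Lemma~\ref{contract} contracts exactly the divisors whose coefficients were raised. We obtain a $\Q$-factorial projective model $Y$ over $\cO_\nu$ which contains $E$ and whose special fibre is supported on $u$. The push-forward $\Theta_Y$ is effective, it contains $E+bu$, and $(Y,\Theta_Y)$ is lc and crepant to $\Theta$.

By properness, the normalization of $E$ contains a prime divisor $u_E$ over $\nu''$. It lies in $u$. By the formula for the different~\cite[Chapter 4]{Kol13}, its coefficient there is either $1$, or at least $(j-1+b)/j\ge b$ for some integer $j\ge1$. Thus $a(u_E)\le1-b$.

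For the last claim, choose $\gamma$ so that the minimum of $a$ is zero.
\end{proof}

We call a field obtained by iterating $L\rightsquigarrow L_E$ a \emph{stratum}. Lemma~\ref{source} holds for all strata.

\begin{cor}\label{vertical}
Let $(L,\omega)$ be Calabi--Yau over $K$, with $K$ algebraically closed in $L$. Let $Q$ be a prime divisor of $K$ with $A_K(Q)=0$ and residue field $\kappa$. For each prime divisor $E$ over $Q$ with $A_\omega(E)=0$, the field $L_E$ is Calabi--Yau over $\kappa$. Fix a prime divisor $\nu$ of $\kappa$, and $\gamma$ such that the weight is non-negative on all these fields. Then $\fm(L_E,\nu')$ depends neither on $E$ nor on the place $\nu'$.
\end{cor}

\begin{proof}
By Lemma~\ref{contract}, any two such divisors lie on a dlt model over $\cO_Q$ whose special fibre consists of lc places. Its components are normal, and two of them which meet have a common stratum. After henselizing $\kappa$ at $\nu$, the components correspond to the pairs $(E,\nu')$. The special fibre is geometrically connected, so Lemma~\ref{source} applies along a chain of components.
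\end{proof}

\subsection{Integral points in bounded families}

A class of extensions $L/K$ with forms $\omega$ is \emph{bounded} if the degree of $\omega$ is bounded and each $L$ has a normal projective model over $K$ of bounded degree, in a projective space of bounded dimension, on which the zeros and poles of $\omega$ have bounded degree. For $f\in L^*$ we write $\deg f$ for the degree of its polar divisor on this model.

Suppose that the members are Calabi--Yau, with $K$ algebraically closed in $L$. By Noetherian induction we may suppose that they come from one family $\pi\colon\cV\to T$ with a relative form $\varpi$. Thus each member is the fibre over a $K$-point $y$ of an arbitrarily small dense open subset of $T$, and $\omega=\varpi_y\otimes\omega_K$ for some form $\omega_K$ on $K$. By semicontinuity, $\Delta^-$ has numerical dimension zero on the generic fibre, so the generic fibre is Calabi--Yau too.

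By~\cite{AK00} we may take $\pi$ projective and toroidal, with $T$ smooth and projective and $\Div\varpi$ supported on the boundary. We may also arrange that the map of cone complexes $\pi\colon\Sigma\to\Sigma_T$ sends cones onto cones. The order of $\varpi$ as a relative logarithmic form, divided by its degree, is linear on each cone of $\Sigma$. Let $\mu(\beta)$ be its minimum on $\Sigma_\beta=\pi^{-1}(\beta)$. After subdividing, $\mu$ is linear on each cone. Subtracting $\mu\circ\pi$ from the order of $\varpi$, we get a function $\bar A\ge0$ on $\Sigma$ which is linear on each cone.

A prime divisor $\nu$ of $K$ gives a map $\Spec\cO_\nu\to T$, whose contact order with the boundary is an integral point $\beta\in\Sigma_T$. The normalized base change of $\cV$ is log smooth over $\cO_\nu$. Its monomial valuations with $u(t)=1$ form a polyhedral complex $\Sk$. This complex maps onto $\Sigma_\beta$, isomorphically on each cell. Fix norms on the cones of $\Sigma$. We need three properties.

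\smallskip
(T1) \emph{A valuation $u$ over $\nu$ has a tropicalization $x\in\Sigma$ with $\pi(x)=u(t)\beta$, which is integral if $u$ is. We have}
$$
A_\omega(u)\ge\bar A(x)+u(t)A_K(\nu),\qquad A_K(\nu)=\mu(\beta)+A_{\omega_K}(\nu),
$$
\emph{with equality exactly for monomial $u$. A monomial valuation is integral if $x$ and $u(t)$ are.}

This is the usual description of a log smooth model. It shows that $A_K$ has bounded index, and that some minimizing prime divisor has bounded multiplicity.

\smallskip
(T2) \emph{A piecewise linear path in $\Sigma_\beta$ lifts to $\Sk$ from any lift of its initial point.}

Passing from a cell to a face is always possible. For the converse, note that a closed stratum of $\cV$ is proper with normal fibres over the open stratum of $T$ below it. Its Stein factorization is therefore \'etale there. Hence each component of each such fibre meets every smaller stratum of that closed stratum which dominates the same stratum of $T$.

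\smallskip
(T3) \emph{For $f\in L^*$, the function $u\mapsto u(f)$ is $(C\deg f)$-Lipschitz on each cell of $\Sk$, with $C$ depending only on the class.}

Indeed, toroidal monomials together with general coordinates on the stratum form a transcendence basis $z$ of bounded degree, on which the valuations of the cell are Gauss valuations. The characteristic polynomial of $f$ over $K(z)$ has bounded degree, and its coefficients have degree $O(\deg f)$. The continuous function $u(f)$ is always one of the slopes of its Newton polygon, and these slopes are $O(\deg f)$-Lipschitz.

\begin{thm}\label{near}
Fix a bounded class as above and $M\ge1$. There is $C$ with the following property. Let $a\ge0$ be a weight, and let $u$ be a prime divisor over $\nu$ with $a(u)<1$ and $u(t)\le M$. Let $p$ be any minimizer with $p(t)=1$. Then there is a prime divisor $u'$ over $\nu$ such that
$$
a(u')\le a(u)\quad\text{and}\quad\Big|\frac{u'(f)}{u'(t)}-p(f)\Big|\le C\deg f\quad\text{for all }f\in L^*.
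$$
\end{thm}

\begin{proof}
Let $\gamma\ge0$ now denote the minimum of $a(u)/u(t)$. By (T1)--(T3) it suffices to prove the following statement about $\Sigma$. Let $x$ and $\beta$ be integral, with $\pi(x)=m\beta$, $1\le m\le M$ and $\bar A(x)+\gamma m<1$. Let $p\in\Sigma_\beta$ satisfy $\bar A(p)=0$. Then there are an integral $x'$ and an integer $m'\ge1$ with
$$
\pi(x')=m'\beta,\qquad\bar A(x')+\gamma m'\le\bar A(x)+\gamma m,
$$
such that $x'/m'$ is joined to $p$ by a path in $\Sigma_\beta$ of length at most $C$.

Suppose that $(x_i,p_i,\beta_i,\gamma_i)$ are counterexamples with $C\to\infty$. We may assume that $m$ is constant and that $x_i\in\sigma$, $p_i\in\sigma'$ for fixed cones, with $\bar A|_{\sigma'}=0$. Choose integral generators $(y_k,q_k)$ of the cone $\{(y,q)\in\sigma\times\sigma';\ \pi(y)=\pi(q)\}$, and write
$$
(x_i/m,p_i)=\sum_k\lambda_{ik}(y_k,q_k),\qquad\lambda_{ik}\ge0.
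$$
On a subsequence, $\lambda_{ik}\to\infty$ for $k$ in a set $I$, and the other coefficients are bounded. Since $\bar A(x_i)<1$, we have $\bar A(y_k)=0$ for $k\in I$.

Subtract $\sum_{k\in I}\lfloor\lambda_{ik}\rfloor(y_k,q_k)$. The remainder $(x^0/m,p^0_i)$ is bounded, and $x^0$ and $\beta^0=\pi(p_i^0)$ are integral. So we may assume that $x^0$ and $\beta^0$ do not depend on $i$. Note that $\bar A(x^0)=\bar A(x_i)$. Put
$$
(y,q)=\sum_{k\in I}(y_k,q_k),\qquad q^{(i)}=\sum_{k\in I}\lfloor\lambda_{ik}\rfloor q_k .
$$

Multiply $\cV\to T$ by $\bA^2$, and equip the total space with a form whose log discrepancy is $\bar A$ over the cone $\pi(\sigma')\times\R^2_{\ge0}$. The point $(\pi(q);1,0)$ is a prime divisor $Q$ of the base. The points $(y;1,0)$ and $(q;1,0)$ are lc places $E_y$ and $E_q$ over $Q$, of multiplicity one. The point $(\beta^0;0,1)$ induces a prime divisor $\nu^0$ of the residue field of $Q$.

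The valuations of $E_q$ over $\nu^0$ tropicalize to the star
$$
\Sigma^q=\bigcup_{\sigma''\ni q}(\sigma''+\R q),
$$
and the places correspond to the connected components of the fibre of $\Sigma^q$ over $\beta^0$. All the points $p_i^0$ lie in one cell of this fibre. The point $x^0$ gives an integral valuation of $E_y$ over $\nu^0$, of weight $\bar A(x^0)+\gamma_im<1$. By Corollary~\ref{vertical}, there is an integral $x''\in\Sigma^q$ with $\pi(x'')=m'\beta^0$ and no larger weight, such that $x''/m'$ lies in the component of the $p_i^0$.

The pairs $(\bar A(x''),m')$ available in this component have finitely many minimal elements for the product order. So we may take $x''$ and $m'$ independent of $i$. Join $x''/m'$ to $p_i^0$ by paths of bounded length, in a fixed compact polyhedral subset of the fibre. For $i\gg0$, translation by $q^{(i)}$ carries these paths into $\Sigma_{\beta_i}$. Then $x'=x''+m'q^{(i)}$ has all the required properties with a fixed $C$, a contradiction.
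\end{proof}

The next lemma will show that the strata we meet are bounded. It is close to the boundedness results of~\cite{JJZ25}. We prove it because we need it over fields which are not algebraically closed.

\begin{lem}\label{bdd}
Consider a class of fields $K\subset K_1\subset L$ with forms $\omega$, such that:
\begin{itemize}
\item[a)] $K_1$ is the function field of a normal projective $K$-variety $F$ of bounded degree.
\item[b)] $(L/K_1,\omega)$ is bounded and Calabi--Yau, with $A_\omega>0$ on horizontal prime divisors.
\item[c)] For each prime divisor $Q$ on $F$, the minimum of $A_\omega(u)/u(t)$ has the same value $b(Q)\in[0,1]$ over all places. For $Q$ outside a divisor of bounded degree, $b(Q)=1$ and every place carries a minimizing prime divisor of multiplicity one.
\end{itemize}
Then $(L/K,\omega)$ is bounded, and the rational map to $F$ has bounded degree.
\end{lem}

\begin{proof}
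Let $K_1'$ be the algebraic closure of $K_1$ in $L$. Apply Lemma~\ref{contract} to the generic fibres of the families in b). It shows that $L$ is the function field of a klt Calabi--Yau pair $(W,\Delta)$ over $K_1'$, with a very ample polarization of bounded degree.

For such a pair, $\operatorname{Aut}^0(W,\Delta)$ is an abelian variety of dimension $h^1(\cO_W)$~\cite{Amb05,Xu20}. Hence polarized automorphism groups are finite, and algebraically equivalent polarizations differ by an automorphism. So our polarized pairs are parametrized by a Deligne--Mumford stack of finite type. By~\cite[Th\'eor\`eme 6.1]{LMB00} and Noetherian induction, we may suppose that this stack is $[T^\circ/G]$, with $T^\circ$ smooth and $G$ finite. We may also suppose that the universal family $\cU\to T^\circ$ has a fibrewise log resolution, and carries a relative form $\varpi$ without vertical zeros or poles.

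On a compactification $T$ as above, the function $\mu$ defines the moduli divisor $M$, supported on $T\setminus T^\circ$. By the preceding paragraph the family has maximal variation, even when the polarization is forgotten. So $M$ is big, by~\cite[Theorem 3.3]{Amb05}. After shrinking $T^\circ$, it is $\Q$-linearly equivalent to an ample divisor plus an effective divisor supported on $T\setminus T^\circ$.

Each member gives a Galois extension $K_1''/K_1'$ with group contained in $G$, and an equivariant point $y\in T^\circ(K_1'')$. The field $L$ is the field of invariants of $K_1''(\cU_y)$. Let $F''$ be the normalization of $F$ in $K_1''$, and put $B_F=\sum(1-b(Q))Q\ge0$. By (T1), $y^*M$ is $\Q$-linearly equivalent on $F''$ to the pull-back of $-(K_F+B_F)$. Its degree with respect to $\cO_F(1)$ is therefore bounded above. Hence $y\colon F''\dashrightarrow T$ has bounded degree, and so does the divisor $y^{-1}(T\setminus T^\circ)$.

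Let $Q$ lie outside the image of this divisor and outside the divisor in c), and let $Q''$ be a prime divisor on $F''$ over $Q$. Over $Q''$, the family $\cU_y$ has a klt special fibre, which is the unique minimizer. The inertia group acts faithfully on this fibre, since it is a group of automorphisms of the polarized pair. So the corresponding minimizing prime divisor of $L$ has multiplicity equal to the ramification index of $Q''$ over $Q$. By c), this index is one.

Thus $F''\to F$ has bounded degree and a branch divisor of bounded degree. It follows that $F''$, with its Galois action, is bounded over $K$. Write $\omega=\varpi_y\otimes\omega''$. By (T1), the zeros and poles of $\omega''$ are bounded in terms of $B_F$, the ramification and $y^*M$. So $K_1''(\cU_y)$, with its form and its Galois action, is bounded over $K$. The same then holds for its field of invariants $L$.
\end{proof}

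\subsection{A generalization of the flatness theorem}

Let $G$ be a geometrically connected projective model of $L$ over $K$, of Fano type. Let $A$ be of Calabi--Yau type and of index $n$, effective on $G$ and non-negative on horizontal valuations.

\begin{defn}
Let $R\in\Q_{>0}$. A function $\psi$ on valuations is \emph{$R$-slow} if $\psi\ge0$ on horizontal valuations, and $A+R\psi$ is of Calabi--Yau type and effective on $G$. We put
$$
\psi_K(\nu)=\min\{\psi(p);\ p\text{ is a minimizer for }A\text{ and }p|_K=\nu\}.
$$
\end{defn}

In the toric case, $\psi$ is a convex function which is at most $1/R$ on the primitive generators of the fan of $G$. Its sublevel sets in a fibre are then wide. The next lemma is a variant of the ``uniform linear chamber'' of~\cite{OAI2}.

\begin{lem}\label{chamber}
There is a rational $\theta\in(0,1)$, depending only on $n$ and the dimension, such that $(A+\rho\psi)_K=A_K+\rho\psi_K$ whenever $\psi$ is $R$-slow and $0<\rho\le\theta R$.
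\end{lem}

\begin{proof}
It suffices to show that a prime divisor $p$ over $\nu$ which is a minimizer for $A+\rho\psi$ is a minimizer for $A$. Subtract a multiple of $u(t)$ from $A+\rho\psi$, so that it vanishes at $p$. Mix the resulting generalized sub-pair with a small multiple of a klt log Fano structure on $G$, and replace the nef part by a general divisor. The construction in Lemma~\ref{source} then gives a $\Q$-factorial model $Y$ over $\cO_\nu$ whose special fibre is supported on $p$. By also raising the coefficients of all horizontal divisors exceptional over $G$, we make its generic fibre isomorphic to $G$ in codimension one.

Let $B$ be the horizontal boundary on $Y$ defined by $A$, and let $\bM$ be the nef part of $A$. We have $A+\rho\psi=(1-\frac\rho R)A+\frac\rho R(A+R\psi)$. Dropping the contribution of the second summand, which is effective, we see that $(Y,p+(1-\theta)(B+\bM))$ is generalized lc. By the ACC for generalized lc thresholds~\cite[Theorem 1.5]{BZ16}, so is $(Y,p+B+\bM)$ if $\theta$ is small. The special fibre is irreducible, so the log discrepancy of this pair differs from $A$ by a multiple of $u(t)$. Hence $p$ is a minimizer for $A$.
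\end{proof}

\begin{thm}\label{flat}
Fix the dimension, $n$ and $\gamma_0>0$. There is $C$ with the following property. Let $A=A_\omega$ be as above, with $\omega$ of degree $n$, and let $\psi$ be $R$-slow. Let $a$ be a weight such that $a(u)\ge\gamma_0u(t)$ for all $u$ over $\nu$. Then for every prime divisor $u$ over $\nu$ with $a(u)<1$, there is a prime divisor $u'$ over $\nu$ with
$$
a(u')\le a(u)\quad\text{and}\quad\frac{\psi(u')}{u'(t)}\le\psi_K(\nu)+\frac CR .
$$
\end{thm}

Note that $G$ need not belong to a bounded family, even birationally.

\begin{proof}
\emph{Step 1: the tower.} We construct fields $L=K_m\supset\dots\supset K_0=K$, with Fano type models $Z_j$ over $K$, and strata $L=L_m,\dots,L_0$ with $K_j\subset L_j$. They will have these properties:
\begin{itemize}
\item $A_j=A_{K_j}$ has bounded index $n_j$ and is effective on $Z_j$;
\item $\psi_j=\psi_{K_j}$ is $(R/C)$-slow on $Z_j$;
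\item $L_j/K_j$ is bounded and has no horizontal lc place;
\item $L_j/K_{j-1}$ is bounded, and $L_{j-1}$ is a stratum of it.
\end{itemize}
Start with $Z_m=G$. Suppose that $Z_j$ and $L_j$ are given, with $\dim Z_j>0$. After a small $\Q$-factorialization, extract the exceptional divisors with $A_{Z_j}<1/n_j$. They have $A_j=0$, and both $A_j$ and $A_j+(R/C)\psi_j$ remain effective. Now run an MMP for the canonical divisor. It ends with a Mori fibre space $Z_j'\to Z_{j-1}$, whose generic fibre $F_j$ is a $\frac1{n_j}$-lc Fano variety. By~\cite{Bir21}, $F_j$ has bounded degree. Discriminants are effective on $Z_{j-1}$, because each prime divisor on it is dominated by one on $Z_j'$. Hence $\psi_{j-1}$ is $(R/C)$-slow for a larger $C$, by Lemma~\ref{chamber}.

Every prime divisor $Q$ on $Z'_j$ lies under a prime divisor of $L$ with $A\le1$. If $A_j(Q)=0$, take a minimizer. Otherwise $Q$ is a divisor on $Z_j$, so it is dominated by a divisor on $Z'_{j+1}$, and we use descending induction. By Lemma~\ref{contract} over $F_j$, it follows inductively that $L$ is Calabi--Yau over $K_{j-1}$. So is its stratum $L_j$.

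We check condition c) of Lemma~\ref{bdd} for $K_{j-1}\subset K_j\subset L_j$. By Lemma~\ref{source}, the minimum over every place equals $A_j(Q)$. The divisors on $F_j$ with $A_j<1$ have bounded total degree, since $A_j$ is of Calabi--Yau type and has bounded index. If $A_j(Q)=1$, then the lift found above is a minimizer of multiplicity one. Apply Lemma~\ref{source} to the weight over $Q$ which takes the value $\frac12$ on this lift. It gives a minimizer of multiplicity one over every place for $L_j$.

By Lemma~\ref{bdd}, $L_j/K_{j-1}$ is bounded. By (T1) and Lemma~\ref{source}, $A_{j-1}$ has bounded index. Take for $L_{j-1}$ a minimal lc stratum on a bounded log resolution of $L_j/K_{j-1}$.

\emph{Step 2: descent and ascent.} By Lemma~\ref{source}, there is a prime divisor $u_0$ of $L_0$ over $\nu$ with $a(u_0)\le a(u)$. We construct prime divisors $u_j$ of $L_j$ over $\nu$ such that
\begin{equation}\label{step}
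a(u_j)\le a(u_{j-1}),\qquad\frac{\psi_j(u_j)}{u_j(t)}\le\frac{\psi_{j-1}(u_{j-1})}{u_{j-1}(t)}+\frac CR .
\end{equation}
Here $\psi_j$ is evaluated on the restriction to $K_j$. Then $u'=u_m$ proves the theorem.

Let $\nu_{j-1}$ be the prime divisor of $K_{j-1}$ below $u_{j-1}$, and let $\nu'$ be the place for $L_j/K_{j-1}$ below $u_{j-1}$. By Lemma~\ref{source}.1), $u_{j-1}$ lifts to a prime divisor of $L_j$ over $\nu'$ with the same weight. Its multiplicity is at most $1/\gamma_0$.

Choose a minimizer $p_j$ of $K_j$ over $\nu_{j-1}$ which computes $\psi_{j-1}(\nu_{j-1})$. Since $K_{j-1}$ is algebraically closed in $K_j$, some place of $p_j$ for $L_j/K_j$ lies over $\nu'$. By the last claim of Lemma~\ref{source}, $p_j$ therefore extends to a minimizer $p$ of $L_j$ over $\nu'$. Normalize so that $p(t)=1$. Theorem~\ref{near} gives $u_j$ with $a(u_j)\le a(u_{j-1})$ and
\begin{equation}\label{close}
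|u_j(f)/u_j(t)-p(f)|\le C\deg f
\end{equation}
for all rational functions $f\ne0$ on $F_j$.

It remains to compare the values of $\psi_j$. Choose $\bK$ with trace of bounded degree on $F_j$. Then $(R/C)\psi_j=\bM'-\bM$ is the difference of the nef parts of two functions which are effective on $F_j$. Their traces on $F_j$ are at most $-K_{F_j}$. Approximating nef divisors by ample ones, we see that each of $\bM,\bM'$ is a pointwise limit of functions $-\frac1k\min_lu(f_l)$ with $\deg f_l\le Ck$. So~\eqref{close} gives $|\psi_j(u_j)/u_j(t)-\psi_j(p)|\le C/R$, which proves~\eqref{step}.
\end{proof}

\begin{cor}\label{lift}
There is $M$, depending only on $n$ and the dimension, such that for every $\kappa>0$ and every $\nu$ there is a prime divisor $u$ over $\nu$ with
$$
u(t)\le M,\qquad A(u)\le u(t)A_K(\nu)+\kappa,\qquad\psi(u)\le u(t)\psi_K(\nu)+C(\kappa)/R .
$$
\end{cor}

\begin{proof}
Since $L_0/K$ is bounded, (T1) and Lemma~\ref{source}.1) give a minimizing prime divisor of multiplicity at most some $M$. For rational $\kappa<1$, apply Theorem~\ref{flat} to it, with the weight $A(u)+(\kappa/M-A_K(\nu))u(t)$.
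\end{proof}

\section{Reductions of Fano cones}

Let $(X,B)$ be an affine klt pair of dimension $d\ge2$, with a faithful $\Gm$-action which preserves $B$ and contracts $X$ to a point $P$. Let $\alpha$ be the log discrepancy of the prime divisor $S_0$ defined by the grading. We call the cone \emph{$c$-balanced} if
$$
\lct_P(X,B;\Div f)\ge\frac{c\,\alpha}{\deg f}
$$
for every homogeneous regular function $f\ne 0$ of positive degree. In this section $\deg$ refers to the grading.

We fix a sequence of $c$-balanced cones $(X_i,B_i)$ of dimension $d$, with $r$-hyperstandard coefficients and $\mld_P(X_i,B_i)\ge\epsilon/2$. We omit the index $i$ and pass to subsequences freely. The letter $C$ denotes constants independent of $i$, and $o(1)$ refers to $i\to\infty$. We have $\alpha\ge\epsilon/2$, but $\alpha$ may be unbounded.

\subsection{A norm on valuations}

Let $L=\C(X)$ and $S=(X\setminus P)/\Gm$. Compactify $X\setminus P\to S$ by its two sections $S_0$ and $S_\infty$. This gives a projective variety $V$ of Fano type. The quotient pair $(S,B_S)$ is klt log Fano, with $r$-hyperstandard coefficients. By~\cite[Theorem 1.7]{Bir19} it has an lc complement $\Delta_S\ge B_S$ of bounded index $n_0$.

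The product of the corresponding form on $S$ with the invariant form on $\Gm$ is an invariant form $\omega$ on $L$. Put $A=A_\omega\ge0$. The boundary of $\omega$ on $V$ is $\Delta=B+S_0+S_\infty+N$, where $N\ge0$ is the pull-back of $\Delta_S-B_S$. On $X$ we have $N=\Div h$, where $h$ is a rational power of a homogeneous function and $\deg h=\alpha$. For a valuation $u$ of $L$, define its \emph{depth} and its \emph{norm} by
$$
\fd(u)=\alpha\,u(S_0-S_\infty)=\inf_f\frac{\alpha\,u(f)}{\deg f},\qquad\|u\|=A(u)+u(N)+|\fd(u)| .
$$
Here $f$ runs over the homogeneous regular functions of positive degree. We have $u(h)=u(N)+\fd(u)$. The valuation $u$ is centred on $X$ if and only if $\fd(u)\ge0$, and at $P$ if and only if $\fd(u)>0$. In these cases
$$
A_{X,B}(u)=A(u)+u(h)=\|u\|.
$$

An invariant valuation can be \emph{twisted}: we set $u_\lambda(f)=u(f)-\lambda\deg f/\alpha$ for homogeneous $f$ and $\lambda\in\Q$. This preserves $A(u)$ and $u(N)$, and lowers $\fd(u)$ by $\lambda$.

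Put $D=N+\alpha(S_0+S_\infty)$. Suppose that $\Div\varphi+kD\ge0$ on $V$. Then the homogeneous components of $\varphi$ have degrees in $[-k\alpha,k\alpha]$, and
\begin{equation}\label{izumi}
|u(\varphi)|\le Ck\|u\|\quad\text{for every invariant }u .
\end{equation}
The lower bound holds because $u(D)\le\|u\|$. For the upper bound, we may take $\varphi$ homogeneous. Then $\varphi h^k$ is a rational power of a regular function, and has degree at most $2k\alpha$. Apply the balanced condition to it, at the twist of $u$ which has depth zero.

For rational $\Lambda\ge2$ define the support function
$$
\psi^\Lambda(u)=u(h)+\Lambda\max(0,-\fd(u))\ge0 .
$$
Note that $A+\psi^2=\|\cdot\|$.

\subsection{Dividing out the short divisors}

Let $\delta<\min(1/n_0,\epsilon/2,\theta/2)$ be a positive rational number. A prime divisor $u$ is \emph{$\delta$-short} if $\|u\|<\delta$. The norm is the log discrepancy of a sub-klt pair. So there are finitely many short divisors, and they are invariant. They have $A=0$, so they can be extracted on a $\Q$-factorial Fano type model $V_\delta\to V$.

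Let $N^\flat$ be the strict transform of $N$ with its short components removed, and put $D^\flat=N^\flat+\alpha(S_0+S_\infty)$. Define
$$
\cR_k=\{\varphi\in L;\ \Div\varphi+kN^\flat\ge0\text{ on }V_\delta\setminus(S_0\cup S_\infty)\},
$$
and let $K_\delta$ be the field generated by all the $\cR_k$. We use two equivariant models of the extension $L/K_\delta$.

\begin{itemize}
\item[(P)] A $D^\flat$-MMP ends with a fibration $\bar V\to\bar Z$. On $\bar V$, the divisor $D^\flat$ is the pull-back of an effective ample divisor $D_{\bar Z}$.
\item[(A)] Run an $(S_0+S_\infty)$-MMP, and then an $N^\flat$-MMP over the resulting ample model. Remove the support of $S_0+S_\infty$. We get projective contractions $V'\to Z\to Y=\Spec\cR_0$. On $V'$, the divisor $N^\flat$ is the pull-back of an effective ample divisor $N_Z$, and $H^0(Z,kN_Z)=\cR_k$.
\end{itemize}

Both bases have function field $K_\delta$, which is thus algebraically closed in $L$. We replace $\bar Z$ and $Z$ by small $\Q$-factorializations. They are of Fano type, over a point and over $Y$ respectively. The affine variety $Y$ is a cone, possibly a point. The fibration $Z\to Y$ is the counterpart of Ambro's $\epsilon$-lc reduction.

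Write $K=K_\delta$ and $b=A_K\ge 0$. For a valuation $w$ of $K$, let $\|w\|$ be the least norm of an extension of $w$ to $L$. If $w$ is invariant, then $\|w\|$ and $\psi^\Lambda_K(w)$ are computed by invariant extensions, as one sees on an equivariant resolution.

\begin{lem}\label{kiselman}
Let $R=1/(\Lambda\delta)$. Then $\psi^\Lambda$ is $R$-slow on the generic fibre of $V'\to Z$. For $w$ centred on $Z$, we have
$$
b(w)+w(N_Z)\le A_Z(w),\qquad\psi^\Lambda_K(w)\le w(N_Z)+\frac{A_Z(w)}{\theta R}.
$$
For $\Lambda=2$, the second inequality also holds with $(\bar Z,D_{\bar Z})$ in place of $(Z,N_Z)$, for all $w$. Moreover $\|w\|=b(w)+\psi^2_K(w)$.
\end{lem}

\begin{proof}
Let $u$ be a prime divisor on $V'$. If $u$ is short, then $A(u)=0$ and $\psi^\Lambda(u)\le1/R$. Otherwise $u$ is a divisor on $X$, and $\psi^\Lambda(u)$ is its coefficient in $N^\flat$. In both cases
$$
A(u)+u(N_Z)\le1,\qquad A(u)+R\big(\psi^\Lambda(u)-u(N_Z)\big)\le1 .
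$$
This gives slowness. It also shows that the functions $b(w)+w(N_Z)$ and $b(w)+\theta R(\psi^\Lambda_K(w)-w(N_Z))$ are at most $1$ on the prime divisors on $Z$. By Lemma~\ref{chamber} and the canonical bundle formula, they are log discrepancies of generalized pairs on $Z$. Hence they are at most $A_Z(w)$.

The argument for $\bar Z$ is the same, since $\psi^2(S_0)=\psi^2(S_\infty)=\alpha$. The last claim is Lemma~\ref{chamber} with $\rho=1$.
\end{proof}

The fields $K_\delta$ increase as $\delta$ decreases. By a diagonal argument on their transcendence degrees, we find a fixed $\delta_0>0$ and a sequence $\delta_i\to0$ with
$$
K:=K_{\delta_0}=K_{\delta_i}.
$$
From now on, $\bar Z$ and $D^\flat$ refer to $\delta_0$, while $Z$, $N_Z$ and $\cR_k$ refer to $\delta_i$. Thus for $w$ centred on $Z$,
\begin{equation}\label{normZ}
\|w\|\le b(w)+w(N_Z)+o(1)A_Z(w)\le2A_Z(w).
\end{equation}
Put $e=\dim Z$. The next three lemmas are trivial when $e=0$.

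\begin{lem}\label{birational}
For some bounded $m$, the space $W=H^0(V_{\delta_0},mD^\flat)\subset\cR_m$ generates the field $K$.
\end{lem}

\begin{proof}
Apply Corollary~\ref{lift} with $\psi=\psi^2$, $R=1/(2\delta_i)$ and $\kappa=\delta_0/3$. We get a fixed $\delta_1\in(0,1)$ such that, for $i\gg0$, every prime divisor $w$ of $K$ with $\|w\|<\delta_1$ lies under a $\delta_0$-short divisor. Sections of multiples of $D^\flat$ have no pole there, so $w(D_{\bar Z})=0$ for such $w$.

Let $\tilde Z\to\bar Z$ extract the divisors with $A_{\bar Z}<\delta_1/4$. Then $\tilde Z$ is $\frac{\delta_1}4$-lc and of Fano type. We claim that the non-zero coefficients of the pull-back of $D_{\bar Z}$ are bounded away from zero. By the above, such a coefficient occurs only at divisors $w$ with $\|w\|\ge\delta_1$.

If $w$ is extracted, Lemma~\ref{kiselman} gives $\|w\|\le w(D_{\bar Z})+2A_{\bar Z}(w)$, so $w(D_{\bar Z})\ge\delta_1/2$. If $w$ is a component of $D_{\bar Z}$, it is dominated by a component $u$ of $D^\flat$. If $u$ is $S_0$ or $S_\infty$, its coefficient equals $\|u\|$. Otherwise $u$ is a divisor on $X$ with $\delta_0\le\|u\|\le1$, and then its coefficient lies in a fixed finite set. In both cases $\|w\|\le Cw(D_{\bar Z})$, which proves the claim.

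Now use~\cite[Theorem 1.1]{Bir23a}. It states that on a projective $\epsilon'$-lc variety of fixed dimension, a bounded multiple of a nef and big divisor $H\ge0$ is birational, provided that $H-K$ is pseudo-effective and the non-zero coefficients of $H$ are bounded away from zero.
\end{proof}

\begin{lem}\label{compare}
Let $w$ be an invariant valuation of $K$.
\begin{itemize}
\item[1)] If $w$ is a prime divisor, then $\|w\|\ge1/C$.
\item[2)] If $w$ is centred on $Z$, then $A_Z(w)\le C(\|w\|+w(N_Z))$.
\end{itemize}
\end{lem}

\begin{proof}
We may suppose that $w$ is prime. Take a smooth projective model $\tilde Z$ of $K$ which contains $w$ and dominates a compactification of $Z$. Choose it so that the boundary $\tilde B$ of $b$ has simple normal crossings, the nef part $M$ of $b$ descends, and $W$ is the space of sections of a base point free linear system containing a divisor $H\ge0$.

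Choose $G\in|K_{\tilde Z}+(e+1)H|$ and an effective $M'\sim_\Q M+H$. Since $K_{\tilde Z}+\tilde B+M\sim_\Q0$, there is $\varphi\in K^*\otimes\Q$ with
$$
\Div\varphi=G+M'+\tilde B-(e+2)H .
$$
A prime divisor $u$ on $V$ has $b(u|_K)\le A(u)\le1$. So $u|_K$ is not centred in the negative part of $\tilde B$. Hence $u(\varphi)\ge-(e+2)m\,u(D)$, and~\eqref{izumi} gives $|w(\varphi)|\le C\|w\|$.

1) We have $w(\varphi)\ge1-b(w)-(e+2)w(H)$, while $b(w)\le\|w\|$ and $w(H)\le m\|w\|$.

2) Take traces on $Z$. Since $H_Z\le mN_Z$, we get
$$
A_Z(w)-b(w)\le w(\tilde B_Z+M'_Z)\le w(\varphi)+(e+2)m\,w(N_Z).\qedhere
$$
\end{proof}

We recall some facts on the local volume of a klt point of dimension $e$, which is the infimum of $A^e\cdot\vol$ over the valuations centred there. It is at most $e^e$~\cite{LiuX19}. In the presence of a torus or a finite group, invariant valuations suffice to compute it~\cite{LX20,XZ21}. The Cartier index of any $\Q$-Cartier Weil divisor is at most $e^e$ divided by the local volume~\cite[Corollary 1.4]{XZ21}.

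\begin{lem}\label{local}
\begin{itemize}
\item[1)] For some bounded multiple $n$ of $n_0$, the divisor $nN_Z$ is Cartier and generated by $\cR_n$.
\item[2)] If $w$ is invariant, and $w$ and $w_\lambda$ are centred on $Z$, then $|w_\lambda(N_Z)-w(N_Z)|\le C|\lambda|$.
\item[3)] If $w$ is invariant, integral and centred over the vertex of $Y$, then $w_\lambda$ is centred on $Z$ for $0\le\lambda\le1/C$.
\end{itemize}
\end{lem}

\begin{proof}
Let $z\in Z$ be a fixed point. Let $\varphi_z\in\cR_q$ be a homogeneous generator at $z$ of a Cartier multiple $qN_Z$, and write $\deg\varphi_z=q\alpha\ell_z$. Let $W^j$ be the span of the products of $j$ elements of $W$. By Lemma~\ref{birational}, $\dim W^j\ge j^e/e!$.

For $j\in[k/2,k]$ divisible by $q$, the space $W^j\varphi_z^{-mj/q}\subset\cO_{Z,z}$ has degrees in $-mj\alpha\ell_z+[-mk\alpha,mk\alpha]$. For $k\gg0$, at least $(1+|\ell_z|)/C$ of these intervals are pairwise disjoint. The sum $U$ of the corresponding spaces has dimension at least $(1+|\ell_z|)k^e/C$.

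Let $w$ be an invariant valuation centred at $z$. By~\eqref{izumi}, \eqref{normZ} and Lemma~\ref{kiselman}, $w\le CkA_Z(w)$ on $U\setminus0$. Therefore
$$
A_Z(w)^e\vol(w)\ge(1+|\ell_z|)/C .
$$
So the local volume at $z$ is at least $1/C$, and $|\ell_z|\le C$.

Every orbit in $Z$ has a fixed point in its closure. So the invariant open sets on which the $\varphi_z$ generate cover $Z$, and $w(N_Z)=\max_z(-w(\varphi_z)/q)$. This proves 2).

1) A component $w$ of $N_Z$ is dominated by a divisor $u$ on $X$, with some multiplicity $j$. By Lemma~\ref{compare}.1), $1\ge\|u\|\ge j\|w\|\ge j/C$. So $j$ is bounded, and the coefficient of $u$ in $B$ lies in a fixed finite set. Hence a bounded multiple of $N_Z$ is integral. By the bound on local volumes, a further bounded multiple is Cartier at the fixed points, hence everywhere. Now apply the relative effective base point free theorem~\cite{Kol93,Fuj09} to $Z\to Y$.

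3) We may suppose that $Y$ is not a point. We first show that a finite stabilizer $\mu_s$ of a point $z\in Z$ has order $s\le C\alpha$. Let $\mu_g$ be the kernel of the action on $Z$, so that $g\le m\alpha$. If $e=1$, then $s=g$ and we are done.

If $e>1$, take an \'etale slice at $z$. It is a klt germ of dimension $e-1$, on which $\mu_s/\mu_g$ acts faithfully. Choose an invariant valuation of the slice with normalized volume at most $e^e$. It induces an invariant valuation $w'$ of $Z$, centred at the orbit of $z$, with the same log discrepancy.

Some graded piece of $W^k$ has dimension at least $gk^{e-1}/(C\alpha)$. Divide it by a homogeneous local generator of $mkN_Z$ and restrict it to the slice. This embeds it in a single eigenspace of $\mu_s$, and its non-zero elements have value at most $CkA_Z(w')$. Asymptotically, each eigenspace accounts for a fraction $g/s$ of the colength of a valuation ideal. Hence $g/(C\alpha)\le Cg/s$, as claimed.

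Now let $\lambda_0>0$ be maximal such that $w_{\lambda_0}$ is centred on $Y$. Its centre is not the vertex, so its centre on $Z$ has a finite generic stabilizer $\mu_s$. Then some homogeneous rational function $\varphi$ of degree $s$ is a unit at this centre. So $w(\varphi)=\lambda_0s/\alpha$ is a positive integer, and $\lambda_0\ge\alpha/s\ge1/C$.
\end{proof}

For a valuation $v$ centred on $X$, the restriction $v|_K$ is centred on $Z$. Put
$$
A^\flat(v)=A(v)+v(N_Z).
$$
By Lemma~\ref{local}.1), $A^\flat$ takes values in $\frac1n\Z$ on prime divisors. The next theorem is the counterpart of the statement that the projected polytope is still lattice-free.

\begin{thm}\label{reduction}
Let $\epsilon'<1$. Suppose that for each $i$ there is an invariant prime divisor $v$ centred at $P$ with $A^\flat(v)\le\epsilon'$. Then $\limsup_i\mld_P(X_i,B_i)\le\epsilon'$.
\end{thm}

\begin{proof}
Put $w=v|_K$. If $w$ is trivial, then $Y$ is a point, and we replace $v$ by the trivial valuation. Otherwise~\eqref{normZ} and Lemma~\ref{compare} give, for $i\gg0$,
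\begin{equation}\label{wbound}
1/C\le\|w\|\le2\big(b(w)+w(N_Z)\big)\le2 .
\end{equation}

Fix a small rational $\lambda>0$ with $\epsilon'+\lambda<1$, and put $\Lambda=3/\lambda$. The constants $C$ below do not depend on $\lambda$, but the terms $o(1)$ may. By Lemma~\ref{local}, $w_\lambda$ is centred on $Z$ and $w_\lambda(N_Z)\le w(N_Z)+C\lambda$. Also $\|w_\lambda\|\le\|w\|+\lambda$, so $A_Z(w_\lambda)\le C$ by Lemma~\ref{compare}.2). Lemma~\ref{kiselman} now gives
\begin{equation}\label{target}
\psi_K^\Lambda(w_\lambda)\le w(N_Z)+C\lambda+o(1).
\end{equation}

Adjoin a variable $t$, and consider $L(t)/K(t)$ with the form obtained from $\omega$ and $d\log t$. Let $\nu$ and $u$ be the Gauss extensions of $w$ and $v$ with value $1$ on $t$. They are prime divisors. Take the weight $a$ with $\gamma=w(N_Z)+\lambda$. Then $a(u)\le\epsilon'+\lambda<1$, and
\begin{equation}\label{lower}
a(u')\ge\big(b(w)+w(N_Z)+\lambda\big)u'(t)\quad\text{for all }u'\text{ over }\nu .
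\end{equation}

Consider the support function
$$
\psi(u')=u'(h)+\Lambda\max\big(0,\lambda u'(t)-\fd(u')\big).
$$
On horizontal valuations it agrees with $\psi^\Lambda$, so it is $\frac1{\Lambda\delta_i}$-slow. On the Gauss extension of an invariant valuation $p$ of $L$, it equals $\lambda+\psi^\Lambda(p_\lambda)$. Twisting is a bijection between the invariant extensions of $w$ and those of $w_\lambda$, and it preserves $A$. So~\eqref{target} yields $\psi_{K(t)}(\nu)\le\gamma+C\lambda+o(1)$.

Theorem~\ref{flat} gives a prime divisor $u'$ over $\nu$ with $a(u')\le a(u)$ and $\psi(u')\le u'(t)(\gamma+C\lambda+o(1))$. We have $u'(t)\le C$. For $w\ne0$ this follows from~\eqref{wbound} and~\eqref{lower}. For $w=0$ we have $a(u)=\lambda$, so $u'(t)=1$.

Let $v'=u'|_L$. It is an integral valuation with $A(v')\le A(u')$. We obtain
$$
A(v')+v'(h)+\Lambda\max\big(0,\lambda u'(t)-\fd(v')\big)\le\epsilon'+C\lambda+o(1).
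$$
Recall that $v'(h)\ge\fd(v')$. If $\fd(v')\le0$, the left side is at least $\Lambda\lambda=3$, which is impossible for small $\lambda$ and large $i$. Hence $v'$ is centred at $P$, and
$$
\mld_P(X,B)\le A(v')+v'(h)\le\epsilon'+C\lambda+o(1).
$$
Let $i\to\infty$, and then $\lambda\to0$.
\end{proof}

\section{Complements of bounded index}

\begin{thm}\label{balanced}
Fix $d,r\ge1$, $c>0$ and $\epsilon\in(0,1]$. There exist $n$ and $\eta>0$ with the following property. Let $P\in(X,B)$ be a $c$-balanced cone of dimension $d$, with $r$-hyperstandard coefficients and $\mld_P(X,B)>\epsilon-\eta$. Then there is $B^+\ge B$ with $n(K_X+B^+)\sim0$ and $\mld_P(X,B^+)\ge\epsilon$.
\end{thm}

\begin{proof}
The case $d=1$ is clear. Suppose that $d\ge2$ and the statement fails. Take counterexamples $(X_i,B_i)$ for the values $(n,\eta)=(i!,1/i)$. Apply Section 3 to this sequence, and let $n$ be as in Lemma~\ref{local}.1).

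Consider the fractional ideal of all $\varphi\in L$ with $\Div\varphi+nN\ge0$ on $X$. It contains $\cR_n$. Let $\varphi$ be a general linear combination of homogeneous generators, and put
$$
B^+=\Delta|_X+\tfrac1n\Div\varphi .
$$
Then $B^+\ge B$ and $n(K_X+B^+)\sim0$. Take an equivariant log resolution of $\Delta$, of this fractional ideal and of the maximal ideal of $P$. On it, the moving part of $\Div\varphi$ is smooth and transverse to the other divisors. By Lemma~\ref{local}.1), each of these other divisors $v$ satisfies
$$
A_{X,B^+}(v)=A(v)-\tfrac1nv(\varphi)\ge A(v)+v(N_Z)=A^\flat(v)\ge0 .
$$
So $(X,B^+)$ is lc, and $\mld_P(X,B^+)\ge A^\flat(v)$ for some invariant prime divisor $v$ centred at $P$.

For $i\ge n$, the choice of $(X_i,B_i)$ forces $\mld_P(X,B^+)<\epsilon$. Hence $A^\flat(v)\le\epsilon'$, where $\epsilon'$ is the largest element of $\frac1n\Z$ strictly below $\epsilon$. Theorem~\ref{reduction} gives $\limsup\mld_P(X_i,B_i)\le\epsilon'<\epsilon$. This contradicts $\mld_P(X_i,B_i)>\epsilon-1/i$.
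\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The Reeb valuation of a K-semistable log Fano cone minimizes the normalized volume~\cite{LX18}. Choose a rational Reeb vector whose normalized volume is at most twice the minimum. It defines a $\Gm$-action as in Section 3. The uniform Izumi inequality~\cite[Lemma 3.4]{Zhu24} states that for any valuation $v$ centred at a klt point $P$,
$$
\lct_P(X,B;\Div f)\ge c_0(d)\,\frac{\widehat{\vol}(P,X,B)}{\widehat{\vol}(v)}\cdot\frac{A_{X,B}(v)}{v(f)} .
$$
Thus the cone is $\frac12c_0(d)$-balanced, and Theorem~\ref{balanced} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{app}]
a) Apply Theorem~\ref{main} with $\epsilon=a$. The effective $\Q$-Cartier divisor $B^+-B$ has order zero along a divisor computing $\mld_P(X,B)$. So it does not pass through $P$, and $n(K_X+B)$ is Cartier at $P$.

b) Since $B^+\ge B$, Theorem~\ref{main} shows that no value lies in $(\epsilon-\eta,\epsilon)$. Hence no $\epsilon\in(0,1]$ is the limit of a strictly increasing sequence of values.
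\end{proof}

Finally, we record what the theorem gives for an arbitrary germ.

\begin{cor}\label{allklt}
Let $P\in X$ be any klt singularity of dimension $d$, and let $P_0\in X_0$ be its K-semistable degeneration. Let $\epsilon\in(0,1]$. If $\mld_{P_0}(X_0)\ge\epsilon$, then near $P$ there is $B^+\ge0$ with $n(K_X+B^+)\sim0$ and $\mld_P(X,B^+)\ge\epsilon$, where $n$ depends only on $d$ and $\epsilon$.
\end{cor}

\begin{proof}
By~\cite{XZ25,LX18} there is a $\Q$-Gorenstein family $\mathcal X\to\bA^1$ with a section, whose special fibre is $P_0\in X_0$ and whose other fibres are $P\in X$. The fibres are klt, so reflexive powers of the canonical sheaf commute with base change. Hence the complement on $X_0$ given by Theorem~\ref{main} extends to a divisor $\mathcal B$ near $P_0$, with $n(K_{\mathcal X}+\mathcal B)\sim0$. By inversion of adjunction, $(\mathcal X,X_0+\mathcal B)$ is lc near $P_0$.

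Suppose that the restriction of $\mathcal B$ to a general fibre does not have the required property. Then some divisor $E$ centred on the section has log discrepancy $a<\epsilon\le 1$. Extract $E$ alone, on a model where $-E$ is relatively ample. Then $E$ contains the whole fibre over $P_0$, and it meets the strict transform of $X_0$ in a divisor over $P_0$. As in Lemma~\ref{source}, this divisor has coefficient at least $1-a$ in the different. This contradicts the choice of the complement on $X_0$.
\end{proof}

\end{document}
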